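\documentclass[conference,letterpaper,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\RM}{\mathrm{RM}}
\DeclareMathOperator{\codim}{codim}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title{Batch Codes and Locally Correctable Codes\\ Beyond the Quadratic Trade-off}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $k$-batch code stores $n$ bits so that any $k$ requests for them can be served from disjoint sets of positions. For $k=n^{1-\eta}$ the redundancy is at least $n^{1-\eta}-1$, while the best known binary constructions, based on multiplicity codes, have redundancy $n^{1-\Theta(\eta^2)}$. We construct explicit systematic binary linear batch codes with redundancy $n^{1-\eta^{1+o(1)}}$ as $\eta\to0$. This is optimal up to the $o(1)$ term. The codes are obtained from new locally correctable codes of length $N$ with $N^{\eta}$ queries and rate $1-N^{-\eta^{1+o(1)}}$, which are optimal in the same sense. Both results hold for $\eta$ as small as $(\log N)^{-1/2+o(1)}$.
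\end{abstract}

\section{Introduction}
Ishai, Kushilevitz, Ostrovsky and Sahai~\cite{IKOS} introduced batch codes to spread simultaneous requests over the servers of a storage system. Replication serves $k$ requests by multiplying the storage by $k$. Coding does much better: for every $\epsilon<1$ one can serve $k=n^\epsilon$ requests with only $n^{\delta}$ redundant bits, where $\delta<1$. The main asymptotic problem of the subject is to find the best exponent $\delta$ as a function of $\epsilon$.

We study this problem for many requests, $\epsilon=1-\eta$ with $\eta$ small. An average request may then read only about $n^\eta$ positions. So the question is also a basic one about local decoding: how quickly can the rate of a code with $n^\eta$ queries approach one? The saving $1-\delta$ cannot exceed $\eta$, and known constructions save order $\eta^2$. We prove that the optimal saving is $\eta^{1+o(1)}$.

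\subsection{Notation}
We write $[n]=\{1,\dots,n\}$. Logarithms are binary, and all fields are finite of characteristic two. The \emph{redundancy} of a linear code $\cC\subseteq\F^N$ is its codimension. A set $R\subseteq[N]$ is a \emph{recovering set} for a linear function on $\cC$ if this function is a linear combination of the coordinates in $R$.

\begin{definition}
A linear encoding $\F_2^n\to\F_2^N$ is a (primitive) \emph{$k$-batch code} if any $k$ information bits, repetitions allowed, have pairwise disjoint recovering sets. It is \emph{systematic} if the information bits are among the coordinates.
\end{definition}

Let $r_B(n,k)$ be the least possible value of $N-n$, and put
$$
\delta(\epsilon):=\limsup_{n\to\infty}\ \log_n r_B(n,\lfloor n^\epsilon\rfloor).
$$
We also use the all-symbol version of the smooth codes of Katz and Trevisan~\cite{KT}.

\begin{definition}
A linear code $\cC\subseteq\F^N$ is \emph{$L$-smooth} if every coordinate has a random recovering set $R$ such that $|R|\le L$ always, and $\Pr(p\in R)\le L/N$ for every $p\in[N]$.
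\end{definition}

Such a code is \emph{locally correctable}: after any $N/(3L)$ errors, each coordinate can be restored with probability at least $2/3$ by reading at most $L$ positions.

\subsection{Related Work}
The following bounds on the redundancy of binary batch codes are known.
\begin{enumerate}
\item $r_B(n,k)\ge k-1$, since the minimum distance is at least $k$;
\item systematic linear codes with $k\ge3$ need redundancy $\Omega(\sqrt{nk})$, by Li and Wootters~\cite{LW};
\item $r_B(n,k)=O(k^{3/2}\sqrt n\log n)$ for $k=o(n^{1/3}/\log n)$, by Polyanskii and Vorobyev~\cite{PV};
\item $\delta(\epsilon)\le\log_43+(2-\log 3)\epsilon$ for $\epsilon<1/2$, see~\cite{PPV};
\item $\delta(\epsilon)<1$ for every $\epsilon<1$, see~\cite{AY,HPPVY}.
\end{enumerate}

The works closest to ours are those in the last item. Asi and Yaakobi~\cite{AY} use the multiplicity codes of Kopparty, Saraf and Yekhanin~\cite{KSY}. Even for \emph{PIR codes}, where all $k=n^{1-\eta}$ requests are for the same bit, their binary exponent is
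$$
\min_{m}\Big(1-\frac{m\eta-1}{2m(m-1)}\Big)=1-\Big(\frac18+o(1)\Big)\eta^2 .
$$
Holzbaur, Polyanskaya, Polyanskii, Vorobyev and Yaakobi~\cite{HPPVY} obtain the best known batch codes for large $\epsilon$ from lifted multiplicity codes. The gain from lifting is exponentially small in the number $m\ge1/\eta$ of variables, so the saving remains of order $\eta^2$. Thus the known bounds are
\begin{equation}\label{eq:old}
\Omega(\eta^2)\le 1-\delta(1-\eta)\le\eta .
\end{equation}

The square has a simple origin. To reach rate $1-N^{-\tau}$, an $m$-variate multiplicity code stores derivatives of order up to about $N^\tau$. This is about $N^{m\tau}$ symbols per point, and the decoder reads a whole line of points. Hence $\eta$ is of order $1/m+m\tau\ge2\sqrt\tau$.

Other locally correctable codes of high rate were given in~\cite{GKS,HOW}, and a general rate amplification procedure in~\cite{CY}. For constant rate, Kopparty, Meir, Ron-Zewi and Saraf~\cite{KMRS} achieve $\exp(O(\sqrt{\log N\log\log N}))$ queries, again starting from multiplicity codes.

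\subsection{Our contribution}
For $0<\eta\le1$ put
$$
\tau(\eta):=\eta\cdot2^{-9\sqrt{\log(1/\eta)}-76},
$$
so that $\tau(\eta)=\eta^{1+o(1)}$ as $\eta\to0$. We construct binary $N^\eta$-smooth codes with redundancy at most $N^{1-\tau(\eta)}$, and deduce that
\begin{equation}\label{eq:new}
2^{-11}\tau(\eta)\le1-\delta(1-\eta)\le\eta,
\qquad\text{hence}\qquad
\delta(1-\eta)=1-\eta^{1+o(1)} .
\end{equation}
So the upper bound in~\eqref{eq:old} has the correct power of $\eta$. Table~\ref{tab} compares the bounds.

\begin{table}[h]
\caption{Redundancy of Binary Linear Codes as $\eta\to0$}\label{tab}
\centering
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|c|c|c|c|}
\hline
Codes & Known constructions & This paper & Lower bound\\ \hline
$N^\eta$-smooth, length $N$ & $N^{1-\Theta(\eta^2)}$ & $N^{1-\eta^{1+o(1)}}$ (Theorem~\ref{thm:smooth}) & $N^{1-\eta}-1$\\ \hline
$n^{1-\eta}$-batch or PIR, dimension $n$ & $n^{1-\Theta(\eta^2)}$ & $n^{1-\eta^{1+o(1)}}$ (Theorem~\ref{thm:batch}) & $n^{1-\eta}-1$\\ \hline
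\end{tabular}
\end{table}

Our theorems are uniform in $\eta$ and apply down to $2^{(\log N)^{1/2+o(1)}}$ queries, which is essentially the limit of the constant-rate construction in~\cite{KMRS}. The constants in $\tau$ are not optimized. We improve the known bounds for all sufficiently small $\eta$, and claim no improvement at moderate values such as $\eta=1/2$.

The construction makes a Reed--Muller code, which has low rate and very good locality, accessible through sparse maps after a small number of linear constraints are imposed. Several ingredients come from earlier work. Dvir~\cite{Dvir} showed that a locally decodable code with a non-rigid generator matrix yields a locally correctable code of high rate, and Lemma~\ref{lem:smooth} is a version of his argument. Proposition~\ref{prop:field} uses the interpolation and the dimension count behind multiplicity codes~\cite{KSY}, together with evaluation along curves over subfields as in~\cite{BGKM}. Proposition~\ref{prop:tensor} uses Smolyak's truncated tensor expansion~\cite{Smolyak}, with rank in place of approximation error; splittings of Kronecker products into sparse and low-rank parts appear in~\cite{AW,Kivva}. The passage from smooth codes to batch codes goes back to~\cite{IKOS}. What is new is the recursion that alternates the two propositions, and the way unrelated sparse approximations are chained together so that the tensor expansion applies to them.

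\subsection{Outline}
Section~\ref{sec:systems} defines sparse systems and constructs them for Reed--Muller codes. Section~\ref{sec:codes} converts them into smooth codes and batch codes. Section~\ref{sec:conclusion} lists open questions. The two propositions that drive the recursion are proved in the Appendix.

\section{Recursive Construction of Sparse Systems}\label{sec:systems}
A linear map between coordinate spaces is \emph{$\sigma$-sparse} if each row of its matrix has at most $\sigma$ nonzero entries. Sparsity bounds add under sums, and multiply under compositions and tensor products. The $c$ components of a vector in $(\F^N)^c$ are called \emph{blocks}.

\begin{definition}\label{def:system}
A \emph{$(\sigma,\rho,c)$-system} for a linear code $\cC\subseteq\F^N$ consists of $\sigma$-sparse maps
$$
P:\F^N\to\F^N,\qquad A:\F^N\to(\F^N)^c,\qquad B:(\F^N)^c\to\F^N
$$
and a subspace $K\subseteq\F^N$ with $\codim K\le\rho N$, such that
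\begin{enumerate}
\item $Pf=f$ for all $f\in\cC$, and $PK\subseteq\cC$;
\item $AK\subseteq\cC^c$, and $BAw=w$ for all $w\in K$.
\end{enumerate}
\end{definition}

Each of the three parameters may be increased, the last one by adding zero blocks. Property~2) transfers local decoding from $\cC$ to the high-rate code $K$. Property~1) is needed for the recursion.

For a subfield $\F_Q\subseteq\F$ and an integer $d\le Q$, let $\RM(Q,m,d)$ be the code of all tables $(f(x))_{x\in\F_Q^m}$, where $f\in\F[X_1,\dots,X_m]$ has total degree less than $d$. We identify $f$ with its table.

The first operation enlarges the field. Its cost in sparsity does not depend on the number of variables.

\begin{proposition}\label{prop:field}
Let $U\le q$ be powers of two and $Q=qU$. Suppose that $\F$ is an extension of degree at most $D$ of each of $\F_U$, $\F_{q^2}$ and $\F_Q$. Let $m,\mu$ be positive integers with $\mu D\le U$ and $\mu+m\le U$. If $\RM(U,m,\mu)$ has a $(\sigma,\rho,c)$-system, then $\RM(Q,m,\mu q)$ has a $(Q^5\sigma,\ 2\rho+4c/U,\ c)$-system.
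\end{proposition}

The second operation takes a tensor product of many codes. Tensoring their systems directly would multiply the sparsity exponent $\Lambda$ by the number of factors. Given systems at several levels of accuracy, we multiply it only by an absolute constant.

\begin{proposition}\label{prop:tensor}
Let $s\ge2$, $1\le j\le2^s$, $Q\ge8$ and $W\ge24$ be integers, and let $\Lambda\ge1$. Put $t_i=2^{i-s}$ for $i\in[s]$. Suppose that each of the codes $\cC_1,\dots,\cC_j$ has a
$$
(Q^{5+\Lambda t_i},\ 6WQ^{-t_i},\ W)\text{-system for every }i\in[s].
$$
Then $\cC_1\otimes\dots\otimes\cC_j$ has a $(Q^{24\Lambda+16s2^s},\ W'/(2Q),\ W')$-system, where $W'=W^{s2^{s+1}}$.
\end{proposition}

Alternating the two operations gives sparsity $Q^{M^{o(1)}}$ in $M$ variables, where the trivial bound is $Q^M$.

\begin{theorem}\label{thm:system}
Let $s\ge8$ and $e\ge s^{2s}$ be integers, $M=2^{s^2}$ and $Q=2^{eM}$. There is a field $\F\supseteq\F_Q$ with $\log|\F|\le eM^2$ such that, for every $m\in[M]$, the code $\RM(Q,m,Q/M^2)$ has a $(Q^{s48^s},\,Q^{-1/2},\,Q^{1/2})$-system.
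\end{theorem}

\begin{proof}
Put $h=2^e\ge M^3$, and let $\F=\F_{h^D}$ with
$$
D=M\prod_{i=1}^{s-1}(2^i-1)\le M^2 .
$$
Define
$$
\Lambda_0=1,\quad \Lambda_{r+1}=24\Lambda_r+17s2^s,\qquad W_0=M^3,\quad W_{r+1}=W_r^{s2^{s+1}} .
$$
In this proof we let $Q$ vary, and establish the following claim for $r=0,\dots,s$.

\smallskip\noindent\emph{Claim.} Let $1\le m\le2^{sr}$, and let $a,g$ be powers of two with $2^{sr}\le a\le M$ and $M^2\le g\le2^{-sr}M^3$. Then for $Q=h^a$ the code $\RM(Q,m,Q/g)$ has a $(Q^{\Lambda_r},W_r/Q,W_r)$-system.
\smallskip

For $r=0$ the code is a Reed--Solomon code of length $Q$ and dimension $Q/g$. Take $K=\F^Q$, and let $P$ be any projection onto the code. Let $A$ cut its input into $g\le W_0$ equal parts and encode each part systematically. Let $B$ read off the systematic positions. These maps are $Q$-sparse.

Assume the claim for $r$. Let $m,a,g$ be admissible for $r+1$, and put $Q=h^a$ and $\cC=\RM(Q,m,Q/g)$. Write $m=m_1+\dots+m_j$ with $j\le2^s$ and $1\le m_b\le2^{sr}$. Fix $g'\in\{g,2^sg\}$; both values are admissible for $r$. We check that each code $\RM(Q,m_b,Q/g')$ satisfies the hypothesis of Proposition~\ref{prop:tensor} with $\Lambda=\Lambda_r$ and $W=W_r$.

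For $i=s$ this follows directly from the induction hypothesis. For $i<s$ put
$$
U=Q^{t_i}=h^{at_i},\qquad q=Q/U\ge U,\qquad \mu=U/g' .
$$
The exponent $at_i$ is a power of two between $2^{sr}$ and $M/2$. Hence $\RM(U,m_b,\mu)$ has a $(U^{\Lambda_r},W_r/U,W_r)$-system. The sizes $U$, $Q$ and $q^2$ are powers of $h$ with exponents $at_i$, $a$ and $2at_i(2^{s-i}-1)$, all of which divide $D$. Also $\mu D\le U$ and $\mu+m_b\le U/2+M\le U$. Proposition~\ref{prop:field} now gives the required $(Q^{5+\Lambda_rt_i},6W_rQ^{-t_i},W_r)$-system.

By Proposition~\ref{prop:tensor}, both codes
$$
\cT(g'):=\bigotimes_{b=1}^j\RM(Q,m_b,Q/g'),\qquad g'\in\{g,2^sg\},
$$
have $(Q^{\Lambda_{r+1}-1},W_{r+1}/(2Q),W_{r+1})$-systems. Comparing degrees, we get
$$
\cT(2^sg)\subseteq\cC\subseteq\cT(g)\subseteq\RM(Q,m,Q).
$$
There is a $Q$-sparse map $S$ that sends each $f\in\RM(Q,m,Q)$ to the sum of its terms of degree less than $Q/g$. Indeed, to compute $(Sf)(x)$, interpolate $t\mapsto f(tx)$ on $\F_Q$ and add its first $Q/g$ coefficients.

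Take $P$ from the system for $\cT(g)$, take $A,B$ from the system for $\cT(2^sg)$, and let $K$ be the intersection of the subspaces of these two systems. Then $SP$ fixes $\cC$ and maps $K$ into $\cC$, and $A$ maps $K$ to tuples of words of $\cC$. So $(SP,A,B,K)$ is a $(Q^{\Lambda_{r+1}},W_{r+1}/Q,W_{r+1})$-system for $\cC$. The claim follows.

Finally take $r=s$, $a=M$ and $g=M^2$. We have
$$
\Lambda_s\le24^s\big(1+\tfrac{17}{23}s2^s\big)\le s48^s,
\qquad
\log W_s=3s^2(2s)^sM\le eM/2,
$$
where the last step uses $6s^22^s\le s^s$ for $s\ge8$. Thus $W_s\le Q^{1/2}$, as required.
\end{proof}

The simplest case of the expansion used in Proposition~\ref{prop:tensor} shows where the saving comes from.

\begin{example}
Let $E_1$ be a very sparse map on $\F^N$ and $E_2$ a denser one, and suppose that $\Delta=E_2-E_1$ has rank at most $NQ^{-1/2}$. Expand $E_2^{\otimes j}=(E_1+\Delta)^{\otimes j}$. All terms with two or more factors $\Delta$ vanish on a subspace of codimension at most $\binom j2N^j/Q$. Each remaining term uses the denser map in at most one of its $j$ factors.
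\end{example}

\section{Explicit Construction of Smooth Codes and Batch Codes}\label{sec:codes}
We first show that the subspace $K$ of a system, slightly shortened, is a smooth code.

\begin{lemma}\label{lem:smooth}
If $d<Q$ and $\RM(Q,m,d)$ has a $(\sigma,\rho,c)$-system, then there is a $c\sigma^2Q^2$-smooth code over $\F$ of length $N=Q^m$ and redundancy at most $(\rho+1/Q)N$.
\end{lemma}

\begin{proof}
Call a column of $A$ \emph{heavy} if it has more than $c\sigma Q$ nonzero entries. The matrix has at most $c\sigma N$ nonzero entries, so at most $N/Q$ columns are heavy. Our code consists of all $w\in K$ that vanish at the heavy positions. It has the stated redundancy.

For a codeword $w$ write $Aw=(f_1,\dots,f_c)$. Each $f_b$ has degree at most $Q-2$. Power sums over $\F_Q$ with exponents $0,\dots,Q-2$ vanish, so
$$
f_b(x)=\sum_{t\in\F_Q\setminus\{0\}}f_b(x+tv)\qquad\text{for all }x,v\in\F_Q^m .
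$$
Since $w=BAw$, a coordinate of $w$ is a fixed combination of at most $\sigma$ values $f_b(x)$. Choose $v$ uniformly at random and apply the identity to each of them. This expresses the coordinate through at most $\sigma Q$ entries of $Aw$, each of which is uniformly distributed within its block.

Let $R$ be the union of the supports of the corresponding rows of $A$, with the heavy positions removed. Then $R$ is a recovering set and $|R|\le\sigma^2Q$. A position that is not heavy lies in the support of at most $c\sigma Q$ rows. So it belongs to $R$ with probability at most $\sigma Q\cdot c\sigma Q/N$.
\end{proof}

\begin{theorem}\label{thm:smooth}
Fix $\alpha\in(0,1/2)$. For all sufficiently large $N$ and all $\eta$ with $(\log N)^{-1/2+\alpha}\le\eta\le1$, there is a binary linear $N^\eta$-smooth code of length $N$ and redundancy at most $N^{1-\tau(\eta)}$.
\end{theorem}

\begin{remark}
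In an $L$-smooth code, every recovering set of a nonzero coordinate of a codeword meets the support of that codeword. So the minimum distance is at least $N/L$, and the redundancy is at least $N/L-1$. Hence $\tau(\eta)$ cannot be replaced by any constant larger than $\eta$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Put $\lambda=\log(1/\eta)$, let $s$ be the least positive integer with $s(s-7)\ge\lambda+1$, and let $M=2^{s^2}$. Then $s\ge8$ and $(s-1)(s-8)<\lambda+1$. It follows that $s<9+\sqrt\lambda$ and
\begin{equation}\label{eq:s}
s^2<\lambda+9s-7<\lambda+9\sqrt\lambda+74,\qquad\text{so}\qquad \frac1{4M}\ge\tau(\eta).
\end{equation}
Since $\lambda\le(1/2-\alpha)\log\log N$, we have $M^2s^{2s}\le(\log N)^{1-2\alpha+o(1)}$ uniformly in $\eta$. So for large $N$ the integer $e=\lceil(\log N)/M^2\rceil$ is at least $s^{2s}$. Take $Q=2^{eM}$ and $\F$ from Theorem~\ref{thm:system}, and put $\ell=\log|\F|$. Then
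$$
N^{1/M}\le Q\le N^{2/M},\qquad \ell\le eM^2\le Q .
$$

Let $m$ be the largest integer with $\ell Q^m\le N/Q$. Since $Q^3\le N\le Q^M$, we have $1\le m\le M$. By maximality, $Q^m>N/Q^3$. Put $\Lambda=s48^s$. Theorem~\ref{thm:system} and Lemma~\ref{lem:smooth} give a $Q^{2\Lambda+3}$-smooth code over $\F$ of length $Q^m$ and rate at least $1-2Q^{-1/2}$.

Write each symbol as $\ell$ bits in a basis of $\F$ over $\F_2$. Take the direct sum of $\lfloor N/(\ell Q^m)\rfloor$ copies of this binary code, and append fewer than $N/Q$ zero coordinates to reach length $N$. By~\eqref{eq:s}, the redundancy is at most
$$
3NQ^{-1/2}\le NQ^{-1/4}\le N^{1-1/(4M)}\le N^{1-\tau(\eta)} .
$$

To recover a bit, recover the symbol containing it within its own copy. The appended coordinates have the empty recovering set. At most $\ell Q^{2\Lambda+3}$ bits are read, and any given bit is read with probability at most $Q^{2\Lambda+3}/Q^m\le Q^{2\Lambda+6}/N$. So the code is $Q^{2\Lambda+6}$-smooth. Finally, $2\Lambda+6\le2^{7s}$, and the choice of $s$ gives
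$$
Q^{2\Lambda+6}\le N^{2^{7s+1-s^2}}\le N^\eta .
$$
This proves the theorem.
\end{proof}

We can now prove the bound for batch codes.

\begin{theorem}\label{thm:batch}
Fix $\alpha\in(0,1/2)$. For all sufficiently large $n$, all $\eta$ with $(\log n)^{-1/2+\alpha}\le\eta\le1$ and all $k\le n^{1-\eta}$, there is a systematic binary linear $k$-batch code of dimension $n$ and redundancy at most
$$
n^{1-2^{-11}\tau(\eta)} .
$$
In particular, \eqref{eq:new} holds for all $\eta\in(0,1)$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:smooth} with length $N=2n$ and with $\eta/2$, $\alpha/2$ in place of $\eta$, $\alpha$. We get an $L$-smooth code with $L=N^{\eta/2}$. Note that $\tau(\eta/2)\ge2^{-10}\tau(\eta)$, and that $\tau(\eta)\log n\to\infty$ uniformly in our range. So for large $n$ the redundancy is at most
$$
2n^{1-2^{-10}\tau(\eta)}\le n^{1-2^{-11}\tau(\eta)}\le n ,
$$
and the dimension is at least $n$.

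Serve any $k$ requests for coordinates one at a time. At each step the sets already chosen cover fewer than $kL$ positions. A random recovering set for the next request meets them with probability less than $kL^2/N\le1$. Hence a disjoint recovering set can always be chosen.

Choose an information set, fix all but $n$ of its bits to zero, and delete these zero coordinates. The result is a systematic $k$-batch code of dimension $n$ with the same redundancy. The upper bound in~\eqref{eq:new} follows from $r_B(n,k)\ge k-1$.
\end{proof}

\begin{remark}
The proof allows requests for parity bits as well, and the requests may arrive one by one. In particular, every coordinate has $k$ disjoint recovering sets. The codes are explicit. The recursion makes at most $O((s2^{s+1})^s)=O(\log N)$ calls, and each call is deterministic linear algebra on matrices of size polynomial in $N$, over a field with $\log|\F|\le(\log N)^{O(1)}$.
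\end{remark}

\begin{remark}
Throughout the range of Theorem~\ref{thm:smooth} we have $\eta/\tau(\eta)=(\log N)^{o(1)}$. So rate $1-\rho$ is achieved by $L$-smooth codes with
$$
\log L\le\Big(\log\frac1\rho+\sqrt{\log N}\Big)(\log N)^{o(1)} .
$$
Multiplicity codes give $\log L$ of order at least $\sqrt{\log N\cdot\log(1/\rho)}$. For $\rho=2^{-\sqrt{\log N}}$, for instance, $\log L$ drops from $(\log N)^{3/4}$ to $(\log N)^{1/2+o(1)}$, and the exponent $1/2$ is optimal by Remark~1.
\end{remark}

\section{Conclusion}\label{sec:conclusion}
We have shown that the optimal redundancy of binary batch codes for $n^{1-\eta}$ requests is $n^{1-\eta^{1+o(1)}}$, and that the same trade-off holds for PIR codes and smooth locally correctable codes. The exact value of $\delta(\epsilon)$ for fixed $\epsilon$ is not determined here. The loss $2^{O(\sqrt{\log(1/\eta)})}$ comes from the constant $24$ in Proposition~\ref{prop:tensor}, which is paid at each level of the recursion. It would be interesting to know whether $1-\delta(1-\eta)=\Theta(\eta)$, and whether the bound $\Omega(\sqrt{nk})$ of~\cite{LW} has the right exponent when $k$ is close to $n$.

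\appendix
Both proofs use the fact that taking the preimage of a subspace under a linear map does not increase its codimension.

\begin{proof}[Proof of Proposition~\ref{prop:field}]
We begin with an interpolation fact.

\smallskip\noindent$(*)$ \emph{Let $\F'\subseteq\F$ be a subfield with $[\F:\F']\le D$ and $|\F'|\ge dD$, and let $z\in\F^m$. For polynomials $f$ of degree less than $d$, the value $f(z)$ is a fixed linear combination of at most $dD$ values of $f$ on $(\F')^m$.}
\smallskip

Indeed, write $\F=\F'(\theta)$ and $z=\phi(\theta)$, where $\phi\in\F'[t]^m$ has coordinates of degree less than $D$. The polynomial $f(\phi(t))$ has degree less than $dD$. Interpolate it from $dD$ points of $\F'$ and evaluate at $\theta$.

Put $\cC=\RM(U,m,\mu)$, $\cC'=\RM(Q,m,\mu q)$, $X=\F_q^m$ and $N=Q^m=|X|U^m$. For $f\in\cC'$ and $x\in X$, let $f_x(Y)$ be the sum of the terms of $f(x+Y)$ of degree less than $\mu$ in $Y$. The family $(f_x)_{x\in X}$ of Taylor polynomials belongs to the code $\cJ:=\cC^X$, which also has length $N$.

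\emph{From $f$ to its Taylor polynomials.} For $y\in\F_U^m$, the value $f_x(y)$ is the sum of the first $\mu$ coefficients of the univariate polynomial $f(x+ty)$. This polynomial is determined by $Q$ of its values. By $(*)$, each of these is a combination of at most $\mu qD\le Q$ entries of the table of $f$. So there is a $Q^2$-sparse map $T:\F^N\to\F^N$ with $Tf=(f_x)_{x\in X}$ for all $f\in\cC'$.

\emph{From the Taylor polynomials to $f$.} Fix $\zeta\in\F_{q^2}\setminus\F_q$. A point of $\F_{q^2}^m$ has the form $p+\zeta v$ with $p,v\in X$. The polynomial $g(t)=f(p+tv)$ has degree less than $\mu q$, and for each $u\in\F_q$ we have
$$
g(u+t)\equiv f_{p+uv}(tv)\pmod{t^\mu}.
$$
By the Chinese remainder theorem, these $q$ residues determine $g$, and hence $f(p+\zeta v)=g(\zeta)$, linearly. Each residue is determined by $\mu$ values of $f_{p+uv}$. By $(*)$, each such value is a combination of at most $\mu D\le U$ entries of $Tf$. So a value of $f$ on $\F_{q^2}^m$ is a combination of at most $q\mu U\le Q^2$ entries of $Tf$.

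Since $\mu qD\le Q\le q^2$, one more use of $(*)$ expresses each value of $f$ on $\F_Q^m$ through at most $Q$ values on $\F_{q^2}^m$. We obtain a $Q^3$-sparse map $H:\F^N\to\F^N$ with $HTf=f$ for all $f\in\cC'$.

\emph{Dimension count.} In particular, $T$ is injective on $\cC'$. So the codimension of $T\cC'$ in $\cJ$ equals
\begin{equation}\label{eq:count}
q^m\binom{\mu+m-1}{m}-\binom{\mu q+m-1}{m}
\le q^m\,\frac{(\mu+m)^m-\mu^m}{m!}
\le q^m\,\frac{m^2U^{m-1}}{m!}\le\frac{2N}U .
\end{equation}

\emph{The new system.} Let $(P,A,B,K)$ be the system for $\cC$. Applying its maps separately for each $x\in X$ gives $\sigma$-sparse maps $\bar P,\bar A,\bar B$. Together with $K^X$ they form a $(\sigma,\rho,c)$-system for $\cJ$. Define
$$
P'=H\bar PT,\qquad A'=H^{\oplus c}\bar A,\qquad B'=\bar B\,T^{\oplus c},
$$
where $\oplus c$ denotes application to each of the $c$ blocks. These maps are $Q^5\sigma$-sparse. For $f\in\cC'$ we have $Tf\in\cJ$, so $P'f=HTf=f$.

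Let $K'$ consist of all $w\in\F^N$ satisfying
$$
Tw\in K^X,\qquad \bar PTw\in T\cC',\qquad w\in K^X,\qquad \bar Aw\in(T\cC')^c .
$$
The first and third conditions each cost at most $\rho N$ dimensions. They imply $\bar PTw\in\cJ$ and $\bar Aw\in\cJ^c$. By~\eqref{eq:count}, the other two conditions then cost at most $2(c+1)N/U$ further dimensions. So $\codim K'\le(2\rho+4c/U)N$.

For $w\in K'$, the second condition gives $P'w\in\cC'$. The fourth gives $\bar Aw=(Tf_1,\dots,Tf_c)$ with $f_1,\dots,f_c\in\cC'$. Therefore $A'w=(f_1,\dots,f_c)$ and $B'A'w=\bar B\bar Aw=w$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tensor}]
Put $t_0=0$, $\sigma_i=Q^{5+\Lambda t_i}$ and $Z=6(2W)^s$. The first two steps concern a single factor $\cC\subseteq\F^N$ with its systems $(P_i,A_i,B_i,K_i)$, $i\in[s]$.

\emph{Step 1: encodings that leave codewords unchanged.} For $w\in\F^N$ put $w'=w-P_iw$, and define
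$$
\hat A_iw=(P_iw,\ A_iw',\ w'-B_iA_iw')\in(\F^N)^{W+2},
\qquad
\hat B_i(u,v,u')=u+B_iv+u' .
$$
Both maps are $4\sigma_i^3$-sparse. Definition~\ref{def:system} gives the following properties.
\begin{itemize}
\item[(a)] $\hat B_i\hat A_iw=w$ for every $w\in\F^N$.
\item[(b)] $\hat A_if=(f,0,\dots,0)$ for $f\in\cC$.
\item[(c)] If $w\in K_i$ and $w'\in K_i$, then all blocks of $\hat A_iw$ lie in $\cC$. Such $w$ form a subspace of codimension at most $12WQ^{-t_i}N$.
\end{itemize}

\emph{Step 2: chaining the encodings.} Let $Y_i$ be the space of vectors with $(W+2)^i$ blocks. Applied blockwise, $\hat A_i$ maps $Y_{i-1}$ to $Y_i$, and $\hat B_i$ maps $Y_i$ to $Y_{i-1}$. Embed $Y_{i-1}$ in $Y_i$ by replacing each block $u$ with $(u,0,\dots,0)$. Then $\F^N=Y_0\subseteq Y_1\subseteq\dots\subseteq Y_s$ are coordinate subspaces. For $i\in[s]$ define
$$
E_i=\hat A_i\cdots\hat A_1:\F^N\to Y_s,\qquad G_i=\hat B_1\cdots\hat B_i:Y_s\to\F^N,
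$$
where $G_i$ ignores the coordinates outside $Y_i$. By (a), $G_iE_i$ is the identity.

Let $V_i$ be the subspace of all $w$ for which every block of $E_iw$ lies in $\cC$, and let $V_0=0$. Applying (c) to each of the $(W+2)^{i-1}\le(2W)^{i-1}$ blocks fed to $\hat A_i$, we get
\begin{equation}\label{eq:codim}
\codim V_i\le ZQ^{-t_i}N .
\end{equation}
This also holds trivially for $i=0$. By (b),
\begin{equation}\label{eq:stable}
E_iw=E_{i+1}w=\dots=E_sw\qquad\text{for }w\in V_i,\ i\in[s].
\end{equation}
Moreover, $E_if=f$ for all $f\in\cC$ and $i\in[s]$.

Set $E_0=0$ and $G_0=0$, and define $\Delta_i=E_i-E_{i-1}$ and $\nabla_i=G_i-G_{i-1}$. We claim that
\begin{equation}\label{eq:vanish}
\Delta_i\ \text{ and }\ \nabla_iE_s\ \text{ vanish on }V_{i-1}.
\end{equation}
This is trivial for $i=1$. For $i\ge2$ and $w\in V_{i-1}$, equation~\eqref{eq:stable} gives $\Delta_iw=0$ and
$$
\nabla_iE_sw=G_iE_iw-G_{i-1}E_{i-1}w=w-w=0 .
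$$
Since $t_1+\dots+t_i\le2t_i$, we also see that
\begin{equation}\label{eq:sparse}
\Delta_i\ \text{ and }\ \nabla_i\ \text{ are }\ 2\cdot4^sQ^{15s+6\Lambda t_i}\text{-sparse}.
\end{equation}

\emph{Step 3: the truncated tensor product.} Carry out Steps 1 and 2 for each $\cC_b$, marking the resulting objects with a superscript $(b)$. From now on let $\cC=\cC_1\otimes\dots\otimes\cC_j$, and let $N$ be its length. The space $\bigotimes_bY_s^{(b)}$ consists of $c=(W+2)^{sj}\le W'$ blocks of length $N$. Define
$$
\cI=\Big\{(i_1,\dots,i_j)\in[s]^j:\ \sum_bt_{i_b-1}<1\Big\},
\qquad
A=\sum_{\cI}\ \bigotimes_b\Delta^{(b)}_{i_b},
\qquad
B=\sum_{\cI}\ \bigotimes_b\nabla^{(b)}_{i_b}.
$$
Let $Pw$ be the block of $Aw$ corresponding to $\bigotimes_bY_0^{(b)}$.

We have $t_i\le2t_{i-1}+t_1$ for all $i\in[s]$. So every tuple in $\cI$ satisfies $\sum_bt_{i_b}\le2+jt_1\le4$. By~\eqref{eq:sparse} and $2s4^s\le8^s\le Q^s$, the maps $P,A,B$ have sparsity at most
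$$
(2s4^s)^jQ^{15sj+24\Lambda}\le Q^{24\Lambda+16s2^s}.
$$

Let $\pi_i^{(b)}$ be the quotient map with kernel $V_i^{(b)}$, and put
$$
K=\Big(\bigotimes_bV_s^{(b)}\Big)\ \cap\bigcap_{(i_1,\dots,i_j)\in[s]^j\setminus\cI}\ker\Big(\bigotimes_b\pi^{(b)}_{i_b-1}\Big).
$$
By~\eqref{eq:codim}, the first space has codimension at most $jZN/Q$. Ranks multiply under tensor products, so each kernel has codimension at most $Z^jQ^{-\sum_bt_{i_b-1}}N\le Z^jN/Q$. Hence
$$
\codim K\le\frac{2(sZ)^jN}{Q}\le\frac{(24s2^sW^s)^jN}{2Q}\le\frac{W'N}{2Q},
$$
where we used $24s2^s\le W^s$ for $s\ge2$ and $W\ge24$.

It remains to check the two properties in Definition~\ref{def:system}. Put $E=\bigotimes_bE_s^{(b)}$ and $G=\bigotimes_bG_s^{(b)}$, so that $GE$ is the identity. If the sums defining $A$ and $B$ ran over all of $[s]^j$, they would telescope to $E$ and $G$. By~\eqref{eq:vanish}, both
$$
\bigotimes_b\Delta^{(b)}_{i_b}\qquad\text{and}\qquad\Big(\bigotimes_b\nabla^{(b)}_{i_b}\Big)E
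$$
factor through $\bigotimes_b\pi^{(b)}_{i_b-1}$. So they vanish on $K$ for every tuple outside $\cI$. For $w\in K$ it follows that
$$
Aw=Ew\qquad\text{and}\qquad BAw=BEw=GEw=w .
$$
As $w\in\bigotimes_bV_s^{(b)}$, every block of $Ew$ lies in $\cC$. Thus $AK\subseteq\cC^c$ and $PK\subseteq\cC$.

Finally, on $\cC_b$ the map $\Delta_1^{(b)}$ is the inclusion into $Y_0^{(b)}$, and $\Delta_i^{(b)}$ vanishes for $i\ge2$. Since $(1,\dots,1)\in\cI$, we get $Pf=f$ for all $f\in\cC$.
\end{proof}
\end{document}
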